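\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{question}[thm]{Question}

\title{Circular recurrence and the chromatic number of planes over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The unit distance graph of the plane $F^2$ over a number field $F$ inherits colourings from the completions of $F$ and from their products. We prove that there are no better colourings: if $-1$ is not a square in $F$, then $F^2$ is $k$-colourable exactly when an explicit finite product of local planes is. This is a local--global answer to the Hadwiger--Nelson problem over number fields. It implies that, for a positive proportion of the positive integers $d$, the plane over $\bQ(\sqrt d)$ needs as many colours as the Euclidean plane. Like Bulinski's ergodic approach to Magyar's theorem on distances, the proof reduces to an arithmetic factor. The exponential sum estimates for lattice spheres, which are unavailable in two variables, are replaced by a classification of the rotation invariant measures on an adelic solenoid.
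\end{abstract}

\maketitle

\section{Introduction}

\subsection{Combinatorial results}

For a field $F$, let $\chi(F^2)$ be the least number of colours with which $F^2$ can be coloured so that $(x,y)$ and $(x',y')$ receive different colours whenever $(x-x')^2+(y-y')^2=1$. For $F=\bR$ this is the Hadwiger--Nelson problem. The upper bound below is classical, and the lower bound recently replaced de Grey's bound of five \cite{deGrey}.

\begin{thm}[OpenAI \cite{OpenAI}]\label{thm: six}
We have $6\leq\chi(\bR^2)\leq 7$.
\end{thm}

The answer depends strongly on the field. Woodall \cite{Woodall} showed that $\chi(\bQ^2)=2$. The problem of finding $\chi(F^2)$ for algebraic extensions $F$ of $\bQ$ goes back to Benda and Perles \cite{BP} and is recorded in Soifer's book \cite[Chapter 11]{Soifer}. It has been studied by Fischer \cite{Fischer}, Moorhouse \cite{Moorhouse} and Madore \cite{Madore}. For instance, the planes over $\bQ(\sqrt2)$, $\bQ(\sqrt3)$ and $\bQ(\sqrt7)$ have chromatic numbers $2$, $3$ and $3$. In these works the upper bounds come from reduction modulo a prime, and the lower bounds come from explicit finite graphs.

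We show that local colourings give the exact answer for every number field in which $-1$ is not a square. The following special case illustrates the result. To our knowledge, no real quadratic field was previously known to need even five colours.

\begin{prop}[Quadratic fields suffice]\label{prop: quadratic}
Let $d\equiv 7 \pmod 8$ be a positive integer which is a quadratic non-residue modulo each of the thirteen primes $p\equiv 3\pmod 4$ below $100$, for example $d=100!-1$. Then
$$\chi\big(\bQ(\sqrt d)^2\big)=\chi(\bR^2).$$
\end{prop}

By the de Bruijn--Erd\H{o}s theorem \cite{dBE}, the chromatic number of the Euclidean plane is therefore attained by a finite set which can be constructed with ruler and compass. As $\sqrt3\notin\bQ(\sqrt d)$, this set contains no equilateral triangle.

For the general statement we identify $F^2$ with $F(i)$, and we allow any quadratic extension in its place.

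\begin{mydef}[Global and local unit distance graphs]\label{def: graphs}
Throughout, $E/F$ is a quadratic extension of number fields with conjugation $z\mapsto\bar z$. A place $v$ of $F$ is \emph{non-split} if $E_v=E\otimes_F F_v$ is a field, and $\Sigma$ denotes the set of non-split places. For finite $S\subset\Sigma$ put $E_S=\prod_{v\in S}E_v$. If $R$ is one of the rings $E$, $E_v$, $E_S$, then $\Gamma(R)$ is the graph on $R$ in which $z$ and $w$ are adjacent when $(z-w)(\bar z-\bar w)=1$.

For a finite place $v$, let $q_v$ be the size of the residue field of $F_v$. For an integer $k\geq2$, define the finite set
$$S_k=\{v\in\Sigma \ :\ v \text{ is archimedean, or } v \text{ is ramified in } E, \text{ or } q_v<4(k-1)^2\}.$$
\end{mydef}

Thus $\Gamma(F(i))$ is the unit distance graph of $F^2$, and $\Gamma(E_v)=\Gamma(\bC)$ is that of $\bR^2$ for archimedean $v\in\Sigma$. The graph $\Gamma(E_S)$ is the categorical product of the graphs $\Gamma(E_v)$, $v\in S$. For $S=\emptyset$ it is a single loop, which has no proper colouring. Here is our main result.

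\begin{thm}[Local--global principle]\label{thm: main}
For every $k\geq 2$, the graph $\Gamma(E)$ is $k$-colourable if and only if $\Gamma(E_{S_k})$ is $k$-colourable.
\end{thm}

In two situations the product can be replaced by one of its factors. We write $\chi_f(\Gamma)$ for the supremum of the fractional chromatic numbers of the finite subgraphs of $\Gamma$.

\begin{thm}[Hasse principles]\label{thm: hasse}
If $k\in\{2,3\}$, then $\Gamma(E)$ is $k$-colourable if and only if $\Gamma(E_v)$ is $k$-colourable for some $v\in\Sigma$. Moreover,
$$\chi_f(\Gamma(E))=\inf_{v\in\Sigma}\chi_f(\Gamma(E_v)).$$
\end{thm}

Our results do not decide between six and seven in Theorem~\ref{thm: six}, and they give no bound on the size of the finite graphs whose existence they imply. A product of graphs can need fewer colours than each factor \cite{Shitov}, so the following also remains open.

\begin{question}
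Is $\chi(\Gamma(E))$ always equal to $\min_{v\in\Sigma}\chi(\Gamma(E_v))$?
\end{question}

\subsection{Ergodic results}

We deduce these theorems from a recurrence theorem for measure preserving actions.

\begin{mydef}[Systems and Markov operators]
Let $K=\{u\in E : u\bar u=1\}$ be the group of rotations of $E$. A \emph{system} is a measure preserving action of the countable group $E\rtimes K$ on a probability space $(X,\mu)$. We write $T^z$ for the action of $z\in E$, both on $X$ and on $L^2(X,\mu)$. If $B\subset X$ is $K$-invariant, then $\mu(B\cap T^uB)=\mu(B\cap T^1B)$ for all $u\in K$. A \emph{Markov operator} is a linear operator on $L^2(X,\mu)$ which preserves non-negativity, constants and integrals.
\end{mydef}

The next statement is a standard form of Furstenberg's correspondence principle. Its proof is recalled in the appendix.

\begin{prop}[Correspondence principle]\label{prop: correspondence}
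\leavevmode
\begin{enumerate}
\item If $\Gamma(E)$ is $k$-colourable, then some system has a partition into $K$-invariant sets $B_1,\ldots,B_k$ with $\mu(B_j\cap T^1B_j)=0$ for all $j$.
\item Some system has a $K$-invariant set $B$ with $\mu(B)\geq 1/\chi_f(\Gamma(E))$ and $\mu(B\cap T^1B)=0$.
\end{enumerate}
\end{prop}

\begin{thm}[Circular recurrence]\label{thm: recurrence}
Fix $k\geq2$ and a system $(X,\mu)$. There are Markov operators $Q_w$, indexed by $w\in E_{S_k}$, with the following property. Suppose that $B\subset X$ is $K$-invariant, that $w,w'$ are adjacent in $\Gamma(E_{S_k})$, and that
$$\mu\big(\{Q_w\one_B\geq 1/k\}\cap\{Q_{w'}\one_B\geq 1/k\}\big)>0.$$
Then $\mu(B\cap T^1B)>0$.
\end{thm}

In outline, the proof resembles the one Bulinski \cite{Bulinski} used for Magyar's theorem \cite{Magyar} on distances in dense subsets of $\bZ^d$, $d\geq5$. One first shows that spherical averages see only an arithmetic factor of the system. On that factor, frequencies of large denominator are controlled by exponential sums, and one passes to ergodic components of a subgroup on which the set is dense enough. In \cite{Bulinski} the first step rests on the circle method. For circles we use the following theorem instead.

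Let $\bA$ be the ring of adeles of $E$ and let $\bS=\bA/E$. With $\psi$ the standard character of $\bS$, the pairing $(z,x)\mapsto\psi(zx)$ identifies $\bS$ with the dual of the discrete group $E$. Let $\bA_\Sigma\subset\bA$ consist of the adeles which vanish at all places not lying over $\Sigma$, and let $\cC$ be its image in $\bS$. This image is $\sigma$-compact, hence Borel.

\begin{thm}[Rigidity]\label{thm: rigidity}
Let $\sigma$ be a $K$-invariant Borel probability measure on $\bS$ with $\sigma(\cC)=0$. Then $\sigma$ is the Haar measure. Equivalently, $\int\psi(zx)\,d\sigma(x)=0$ for all $z\in E\setminus\{0\}$.
\end{thm}

The closest earlier result is the rigidity theorem in \cite{OpenAI}, where $E$ is the field of all algebraic numbers and only the ordinary continuous characters are excluded. We also take from \cite{OpenAI} the idea of transferring a colouring by a conditional expectation onto a continuous factor. The proof given there uses the divisibility of the group of algebraic rotations. Over a number field this fails, and each non-split prime carries further invariant measures.

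Our proof of Theorem~\ref{thm: rigidity} combines Host's argument \cite{Host} for measures of positive entropy with quantitative recurrence in the style of Boshernitzan \cite{Bosh}. The principle that a multiplicative group of polynomial growth forces positive entropy appears in work of Lindenstrauss \cite{Lind} on $\bQ^\times$ and of Einsiedler and Fish \cite{EF} on the circle. For rigidity on general solenoids under an entropy hypothesis, see \cite{EL}. We give a direct argument and do not quote these results.

Among related work, Li and Su \cite{LiSu} apply the theorem of \cite{OpenAI} to independence ratios. Davies \cite{Davies} and Koshelev, Kupavskii and Voronov \cite{KKV} compare ordinary and measurable colourings of Euclidean spaces. Goswami and Liu \cite{GL} prove recurrence along the hyperbolas $xy=n$, which are the split analogue of our circles.

We use the basic theory of adeles \cite{CF} freely, including weak and strong approximation.

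\section{Main tool from local harmonic analysis}

For $v\in\Sigma$ let $K_v=\{u\in E_v: u\bar u=1\}$. This is a compact group, and we denote its Haar probability measure by $\nu_v$. If $v$ is finite, then $K_v$ lies in the ring of integers $\cO_v$ of $E_v$.

\begin{lemma}[Exponential sums on local circles]\label{lemma: sums}
Let $v\in\Sigma$ be finite and unramified in $E$, and put $q=q_v$. Every non-trivial continuous character $\xi$ of the additive group $\cO_v$ satisfies
$$\left|\int_{K_v}\xi\,d\nu_v\right|\leq\frac{2\sqrt q}{q+1}.$$
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformiser of $F_v$, so that $\cO_v/\varpi\cO_v=\bF_{q^2}$. By Hilbert's Theorem 90, $K_v$ reduces onto the group of the $q+1$ elements of norm one in $\bF_{q^2}$. Let $\ell\geq 1$ be least such that $\xi$ is trivial on $\varpi^\ell\cO_v$.

Suppose that $\ell=1$. Then $\xi(z)=e(cz+\bar c\bar z)$ for some $c\in\bF_{q^2}^\times$ and a non-trivial additive character $e$ of $\bF_q$. Since $\sum_{z}e(tz\bar z)=-q$ for $t\in\bF_q^\times$, completing the square gives
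$$\sum_{z\bar z=1}\xi(z)=\frac1q\sum_{t\in\bF_q}\sum_{z\in\bF_{q^2}}e\big(cz+\bar c\bar z+t(z\bar z-1)\big)=-\sum_{t\in\bF_q^\times}e(-t-c\bar c/t).$$
By Weil's bound for Kloosterman sums \cite{Weil}, this has modulus at most $2\sqrt q$.

Suppose that $\ell\geq2$. For $y\in\cO_v$, the element $(1+\varpi^{\ell-1}y)/(1+\varpi^{\ell-1}\bar y)$ of $K_v$ is congruent to $1+\varpi^{\ell-1}(y-\bar y)$ modulo $\varpi^\ell$. The residues of $y-\bar y$ form an $\bF_q$-line $\Lambda\subset\bF_{q^2}$. The invariance of $\nu_v$ therefore gives
$$\int\xi\,d\nu_v=\int\xi(u)\Big(\frac1q\sum_{x\in\Lambda}\xi(\varpi^{\ell-1}ux)\Big)\,d\nu_v(u).$$
The inner average vanishes unless $u\Lambda$ lies in the kernel of the non-trivial character $x\mapsto\xi(\varpi^{\ell-1}x)$ of $\bF_{q^2}$. That kernel contains at most one line, so this condition determines the residue of $u$ up to sign. Hence the integral has modulus at most $2/(q+1)$.
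\end{proof}

\section{Rotation invariant measures on the solenoid}

In this section we prove Theorem~\ref{thm: rigidity}. Let $\cO$ be the ring of integers of $E$, and put $D=[E:\bQ]$ and $\kappa=1/(8D)$. The \emph{conjugates} of an element of $E$ are its images under the $D$ embeddings into $\bC$. We fix a $K$-invariant probability measure $\sigma$ on $\bS$.

We first choose a rotation which expands strongly at one place and hardly at all elsewhere.

\begin{lemma}\label{lemma: prime}
There are $\beta\geq 1$, a rational prime $p$ which splits completely in $E$, a prime $\fp$ of $E$ above $p$, and an element $a\in K$ with the following properties. We have $p^\kappa\geq4\beta^D$ and $\operatorname{ord}_\fp(a)=-1$. The element $a$ is integral at every finite place other than $\fp$, and its conjugates have modulus at most $\beta$.
\end{lemma}

\begin{proof}
Infinitely many rational primes $p$ split completely in the Hilbert class field of $E$. Any prime $\fp$ of $E$ above such a $p$ is principal, has norm $p$, and differs from $\bar\fp$. By Dirichlet's unit theorem, it has a generator $\pi$ all of whose conjugates have modulus within a bounded factor of $p^{1/D}$. The bound depends only on $E$. So $a=\bar\pi/\pi$ has the required properties, with $\beta$ depending only on $E$. Now take $p$ large.
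\end{proof}

We identify $E_\fp$ with $\bQ_p$ and regard it as the set of adeles vanishing away from $\fp$. It maps injectively into $\bS$. Let $H_j\subset\bS$ be the image of $p^{-j}\bZ_p$. These are compact subgroups, and $aH_j=H_{j+1}$. The group $K$ is generated by $a$ and by $K_0=\{u\in K:\operatorname{ord}_\fp(u)=0\}$, and $K_0$ preserves each $H_j$.

\begin{mydef}[The deterministic part]
For $n\geq1$, let $\rho_n(x)$ be the conditional probability, under $\sigma$, of the coset $x+H_0$ given the coset $x+H_n$. We choose Borel $H_0$-invariant versions with $\sum_{\gamma\in H_n/H_0}\rho_n(x+\gamma)=1$ for every $x$. Then $0<\rho_n\leq 1$ almost everywhere. Put
$$Z=\{x\in\bS\ :\ \rho_1(a^jx)=1\text{ for all }j\in\bZ\}.$$
\end{mydef}

The function $\rho_1$ is $K_0$-invariant almost everywhere, so $Z$ is $K$-invariant up to null sets. Two distinct $H_0$-cosets in one $H_1$-coset cannot both have conditional probability one. Hence
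\begin{equation}\label{eq: separation}
(Z-Z)\cap(H_1\setminus H_0)=\emptyset.
\end{equation}

The complement of $Z$ is handled by Host's method.

\begin{prop}\label{prop: host}
For every $z\in E\setminus\{0\}$ we have $\int_{\bS\setminus Z}\psi(zx)\,d\sigma(x)=0$.
\end{prop}

\begin{proof}
As $\sigma$ is $a$-invariant, the conditional probability of $x+H_j$ given $x+H_{j+1}$ is $\rho_1(a^{-j}x)$. Therefore
$$\rho_n(x)=\prod_{j=0}^{n-1}\rho_1(a^{-j}x)\quad\text{almost everywhere.}$$
The orbit of any $x\notin Z$ meets $\{\rho_1<1-1/m\}$ for some $m$. By Poincar\'e recurrence, for almost every such $x$ the backward orbit meets that set infinitely often. Thus $\rho_n\to0$ almost everywhere on $\bS\setminus Z$.

Multiplying $z$ by a power of $a$ does not change the integral, so we may assume that $\operatorname{ord}_\fp(z)=0$. Given $t\in(\cO/\fp^n)^\times$, choose $w\in\cO$ with $w\equiv t \pmod{\fp^n}$ and $w\equiv1\pmod{\bar\fp^n}$. Then $w/\bar w\in K_0$ is congruent to $t$ modulo $\fp^n$. So there is a set $U_n\subset K_0$ which represents each class of $(\cO/\fp^n)^\times$ exactly once. The function
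$$g_n(x)=\frac1{|U_n|}\sum_{u\in U_n}\psi(uzx)$$
is $H_0$-invariant. The characters $\gamma\mapsto\psi(uz\gamma)$ of $H_n/H_0$, for $u\in U_n$, are distinct. Hence
$$\sum_{\gamma\in H_n/H_0}|g_n(x+\gamma)|^2=\frac{p^n}{|U_n|}\leq2\quad\text{for all }x.$$
Conditioning on the $H_n$-coset shows that $\int|g_n|^2\rho_n^{-1}\,d\sigma\leq2$. By the $K$-invariance of $\sigma$ on $\bS\setminus Z$ and the Cauchy--Schwarz inequality,
$$\left|\int_{\bS\setminus Z}\psi(zx)\,d\sigma\right|^2=\left|\int_{\bS\setminus Z}g_n\,d\sigma\right|^2\leq2\int_{\bS\setminus Z}\rho_n\,d\sigma\longrightarrow0.\qedhere$$
\end{proof}

Next we show that most of $Z$ is covered by few thin boxes. Let $V_n$ be the set of adeles which are integral at all finite places, lie in $p^n\bZ_p$ at $\fp$, and have modulus at most $1$ at all infinite places.

\begin{lemma}\label{lemma: cover}
For every $\eta>0$ there are a Borel set $G\subset Z$ with $\sigma(Z\setminus G)\leq\eta/\kappa$ and a constant $c$ such that the following holds for every $n\geq1$. The set $G$ has a partition into at most $c\,2^{-n}p^{2\kappa n}$ Borel cells, and the difference of any two points in one cell lies in the image of $V_n$.
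\end{lemma}

\begin{proof}
Choose a compact set $C\subset Z$ with $\sigma(Z\setminus C)\leq\eta$. Let $G$ be the set of $x\in Z$ for which
$$J_n(x)=\{1\leq j\leq n\ :\ a^jx\notin C\}$$
has at most $\kappa n$ elements for every $n\geq1$. The maximal ergodic theorem, applied to $\one_{Z\setminus C}$, gives $\sigma(Z\setminus G)\leq\eta/\kappa$.

For a positive integer $m$ and $\delta>0$, let $W(m,\delta)$ be the set of adeles which vanish at $\fp$, are $m$ times an integral element at every other finite place, and have modulus at most $\delta$ at the infinite places. By Lemma~\ref{lemma: prime} we have $aW(m,\delta)\subset W(m,\beta\delta)$. The sets $C-C$ and $H_1\setminus H_0$ are compact, and they are disjoint by \eqref{eq: separation}. So we can fix $m$ and $\delta\leq1$ such that, in $\bS$,
\begin{equation}\label{eq: robust}
(C-C)\cap\big((H_1\setminus H_0)+W(m,\delta)\big)=\emptyset.
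\end{equation}

Choose, in a Borel manner, a representative $s(x)+r(x)\in\bA$ of each $x\in\bS$. Here $s(x)\in\bZ_p$ is the component at $\fp$, and $r(x)$ vanishes at $\fp$, is integral at the other finite places, and lies in a fixed bounded set at infinity. The range of $r$ can be divided into at most $c\beta^{Dn}$ Borel pieces, each having its differences in $W(m,\delta\beta^{-n})$, where $c$ does not depend on $n$. Write $s(x)=\sum_{j\geq1}s_j(x)p^{j-1}$ with digits $0\leq s_j(x)<p$.

Partition $G$ according to the piece containing $r(x)$, the set $J_n(x)$, and the digits $s_j(x)$ for $j\in J_n(x)$. The number of cells is at most
$$c\beta^{Dn}\,2^n\,p^{\kappa n}\leq c\,2^{-n}p^{2\kappa n}.$$
Let $x,x'$ lie in one cell. It suffices to show that $s(x)\equiv s(x')\pmod{p^n}$. If not, let $j\leq n$ be the first position at which their digits differ. Then $j\notin J_n(x)=J_n(x')$, so $a^jx$ and $a^jx'$ lie in $C$. But $a^j(s(x)-s(x'))\in H_1\setminus H_0$ and $a^j(r(x)-r(x'))\in W(m,\delta)$. This contradicts \eqref{eq: robust}.
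\end{proof}

The group $K$ has many elements of small height, so one of them must return a typical point to its own cell. This forces the point to have a very special form.

\begin{prop}\label{prop: deterministic}
We have $\sigma(Z\setminus\cC)=0$.
\end{prop}

\begin{proof}
Take $G$ and its partitions from Lemma~\ref{lemma: cover}. Fix $\theta\in\cO\setminus F$, and put $R_n=\lceil p^{n/(4D)}\rceil$, so that $R_n\geq p^{2\kappa n}$. Consider the rotations
$$u_t=\frac{t+\theta}{t+\bar\theta}\in K,\qquad t=1,\ldots,R_n.$$
Call $x\in G$ \emph{isolated at level $n$} if none of the points $u_su_t^{-1}x$, with $s\neq t$, lies in the cell of $x$ in the $n$th partition. If $I$ is the set of isolated points of one cell, then the sets $u_tI$ are pairwise disjoint, so $\sigma(I)\leq1/R_n$. The points isolated at level $n$ therefore have total measure at most $c\,2^{-n}$. By the Borel--Cantelli lemma, almost every $x\in G$ is isolated at only finitely many levels.

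Fix such an $x$. For each large $n$ there are $s\neq t$ and $b\in V_n$ with $(u_su_t^{-1}-1)x=b$ in $\bS$. We have $u_su_t^{-1}=\alpha/\bar\alpha$, where $\alpha=(s+\theta)(t+\bar\theta)\in\cO$. Put
$$m_n=\alpha-\bar\alpha=(t-s)(\theta-\bar\theta)\in\cO\setminus\{0\},\qquad y_n=\bar\alpha b\in\bA.$$
Then $m_nx=y_n$ in $\bS$. The conjugates of $m_n$ are $O(R_n)$. The adele $y_n$ is integral at all finite places, lies in $p^n\bZ_p$ at $\fp$, and is $O(R_n^2)$ at the infinite places. The implied constants do not depend on $n$.

The adele $m_{n+1}y_n-m_ny_{n+1}$ is zero in $\bS$, so it belongs to $E$. It lies in the ideal $\fp^n$, and its conjugates are $O(R_n^3)$. Its norm is thus divisible by $p^n$ and of size $O(p^{3n/4})$, so it vanishes for large $n$. Consequently the adele $y=y_n/m_n$ is independent of $n$ for large $n$. It represents $x$, because multiplication by $m_n$ is a bijection of $\bS$. The norm of $m_n$ is $O(p^{n/4})$, whence
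$$\operatorname{ord}_\fp(y)\geq n-\operatorname{ord}_\fp(m_n)\geq 3n/4-O(1).$$
Thus $y$ vanishes at $\fp$.

Letting $\eta\to0$, we find that almost every $x\in Z$ has a representative in $\bA^\fp=\{y\in\bA: y_\fp=0\}$. The map $\bA^\fp\to\bS$ is continuous, injective and $K$-equivariant, and $\bA^\fp$ is $\sigma$-compact. So the restriction of $\sigma$ to $Z$ lifts to a finite $K$-invariant measure on $\bA^\fp$.

Let $w$ be a place of $E$ which does not lie over $\Sigma$, so that $w\neq\bar w$. Weak approximation gives $z\in E^\times$ with $|z|_w>|\bar z|_w$. The rotation $z/\bar z$ multiplies $|y_w|_w$ by a constant greater than $1$, so $y_w=0$ almost everywhere by Poincar\'e recurrence. There are countably many places, and hence the lifted measure is carried by $\bA_\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: rigidity}]
If $\sigma(\cC)=0$, then $\sigma(Z)=0$ by Proposition~\ref{prop: deterministic}. Now apply Proposition~\ref{prop: host}.
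\end{proof}

\section{Circular mean ergodic theorem}

Fix a system $(X,\mu)$. We map $E$ into $\bA_\Sigma$ by keeping only the components over $\Sigma$. The image is dense by strong approximation, since some places are omitted.

\begin{mydef}[The non-split factor]
Let $L^2_\Sigma$ be the set of $f\in L^2(X,\mu)$ such that $\|T^{z_n}f-f\|_2\to0$ for every sequence $z_n\in E$ which tends to $0$ in $\bA_\Sigma$. This is a closed subspace, invariant under $E\rtimes K$. Let $P_\Sigma$ be the orthogonal projection onto it.
\end{mydef}

This space takes over the role of the rational Kronecker factor in \cite{Bulinski}. It contains the constants and is closed under complex conjugation and under $f\mapsto|f|$. By Lemma~\ref{lemma: lattice}, $P_\Sigma$ is therefore a conditional expectation. It commutes with the action of $E\rtimes K$.

On $L^2_\Sigma$, the representation $T$ extends by uniform continuity to a strongly continuous unitary representation of $\bA_\Sigma$. The operators $T^y$, $y\in\bA_\Sigma$, are strong limits of operators $T^z$ with $z\in E$. So they too preserve non-negativity, constants and integrals.

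\begin{thm}[Circular mean ergodic theorem]\label{thm: mean}
Let $f\in L^2(X,\mu)$ be $K$-invariant and put $h=f-P_\Sigma f$. Then the translates $T^zh$, $z\in E$, are pairwise orthogonal. In particular, the average of $T^uh$ over any $N$ distinct points $u\in K$ has norm $N^{-1/2}\|h\|_2$, and
\begin{equation}\label{eq: correlation}
\langle T^zf,f\rangle=\langle T^zP_\Sigma f,P_\Sigma f\rangle\quad\text{for all }z\in E\setminus\{0\}.
\end{equation}
\end{thm}

\begin{proof}
Let $\sigma$ be the spectral measure of $h$ on $\bS$, so that $\langle T^zh,h\rangle=\int\psi(zx)\,d\sigma(x)$. It is $K$-invariant because $h$ is. Let $h'$ be the spectral projection of $h$ onto the Borel set $\cC$. If $z_n\to0$ in $\bA_\Sigma$, then $\psi(z_nx)\to1$ for each $x\in\cC$. By dominated convergence,
$$\|T^{z_n}h'-h'\|_2^2=\int_\cC|\psi(z_nx)-1|^2\,d\sigma(x)\longrightarrow0.$$
Hence $h'\in L^2_\Sigma$, and $\sigma(\cC)=\langle h',h\rangle=0$. If $h\neq0$, we normalise $\sigma$ and apply Theorem~\ref{thm: rigidity}, which gives $\langle T^zh,h\rangle=0$ for $z\neq0$. Equation \eqref{eq: correlation} follows since $L^2_\Sigma$ and its orthogonal complement are $T$-invariant.
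\end{proof}

\section{Circular recurrence}

Fix $k\geq2$ and write $S=S_k$. Put
$$Y=\prod_{v\in\Sigma\setminus S}\cO_v,\qquad L=\prod_{v\in\Sigma\setminus S}K_v\subset Y,\qquad \nu=\prod_{v\in\Sigma\setminus S}\nu_v.$$
We regard $E_S$ and the compact group $Y$ as additive subgroups of $\bA_\Sigma$. On $L^2_\Sigma$ define
$$P=\int_YT^y\,dy,\qquad M=\int_LT^y\,d\nu(y),$$
where $dy$ is the Haar probability measure of $Y$. The operator $P$ is the orthogonal projection onto the $Y$-invariant functions. It is a conditional expectation, again by Lemma~\ref{lemma: lattice}.

The space $L^2_\Sigma$ is the orthogonal sum of eigenspaces for the characters $\xi=\prod_v\xi_v$ of $Y$. On the $\xi$-eigenspace, $M$ is multiplication by $\prod_v\int\xi_v\,d\nu_v$. Every $v\in\Sigma\setminus S$ is finite and unramified, with $q_v\geq q_0:=4(k-1)^2$. So Lemma~\ref{lemma: sums} gives
\begin{equation}\label{eq: gap}
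\|M(I-P)\|\leq\lambda:=\frac{2\sqrt{q_0}}{q_0+1}<\frac1{k-1}.
\end{equation}

The next lemma loosely resembles the measure increment in \cite{Bulinski}. We restrict to the ergodic components of $Y$ on which two functions both have mean at least $1/k$. On these components, \eqref{eq: gap} is strong enough to force a correlation.

\begin{lemma}[Passing to dense components]\label{lemma: increment}
Let $g,g'\in L^2_\Sigma$ take values in $[0,1]$, and suppose that
$$C=\{Pg\geq1/k\}\cap\{Pg'\geq1/k\}$$
has positive measure. Then $\langle T^yg',g\rangle>0$ for some $y\in L$.
\end{lemma}

\begin{proof}
Put $\varphi=\one_C\,g/Pg$ and $\varphi'=\one_C\,g'/Pg'$, both defined to be zero off $C$. These functions lie in $L^2_\Sigma$, and $P\varphi=P\varphi'=\one_C$. As $g^2\leq g$,
$$\|\varphi-\one_C\|_2^2=\int_C\frac{P(g^2)}{(Pg)^2}\,d\mu-\mu(C)\leq(k-1)\mu(C),$$
and the same bound holds for $\varphi'$. By \eqref{eq: gap},
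$$\langle M\varphi',\varphi\rangle=\mu(C)+\langle M(\varphi'-\one_C),\varphi-\one_C\rangle\geq\big(1-\lambda(k-1)\big)\mu(C)>0.$$
Hence $\langle T^y\varphi',\varphi\rangle>0$ for some $y\in L$. It remains to note that $0\leq\varphi\leq kg$ and $0\leq\varphi'\leq kg'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: recurrence}]
For $w\in E_S$ let $Q_w=PT^wP_\Sigma$. This is a Markov operator. Let $B,w,w'$ be as in the statement, and put $f=P_\Sigma\one_B$. Lemma~\ref{lemma: increment}, applied to $g=T^wf$ and $g'=T^{w'}f$, gives $y\in L$ with
$$\langle T^{w'-w+y}f,f\rangle>0.$$
Since $w$ and $w'$ are adjacent, the adele $w'-w+y$ belongs to $K_\Sigma=\prod_{v\in\Sigma}K_v$.

The group $K$ is dense in $K_\Sigma$. Indeed, by Hilbert's Theorem 90 each element of $K_v$ has the form $z_v/\bar z_v$, and weak approximation lets us approximate finitely many $z_v$ by a single $z\in E^\times$. By continuity, there is $u\in K$ with $\langle T^uf,f\rangle>0$. Now \eqref{eq: correlation} gives
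$$\mu(B\cap T^1B)=\langle T^u\one_B,\one_B\rangle=\langle T^uf,f\rangle>0.\qedhere$$
\end{proof}

\section{Colourings}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
The diagonal map $\Gamma(E)\to\Gamma(E_{S_k})$ is a graph homomorphism. So a $k$-colouring of $\Gamma(E_{S_k})$ gives one of $\Gamma(E)$.

Conversely, suppose that $\Gamma(E)$ is $k$-colourable. Take $B_1,\ldots,B_k$ from Proposition~\ref{prop: correspondence} and the operators $Q_w$ from Theorem~\ref{thm: recurrence}. Let $W\subset E_{S_k}$ be finite. Almost every $x\in X$ has the following two properties. First, $\sum_jQ_w\one_{B_j}(x)=1$ for each $w\in W$. Second, there are no $j$ and adjacent $w,w'\in W$ for which $Q_w\one_{B_j}(x)$ and $Q_{w'}\one_{B_j}(x)$ are both at least $1/k$.

Fix such an $x$, and colour $w\in W$ with the least $j$ for which $Q_w\one_{B_j}(x)\geq1/k$. This is a proper $k$-colouring of $W$. (In particular, $S_k$ cannot be empty.) The de Bruijn--Erd\H{o}s theorem \cite{dBE} says that a graph is $k$-colourable if all its finite subgraphs are, and this completes the proof.
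\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: hasse}]
We use two facts about categorical products of finitely many finite graphs.
\begin{itemize}
\item For $k\leq3$, the product is $k$-colourable only if one of the factors is. This is elementary for $k=2$ and is due to El-Zahar and Sauer \cite{ES} for $k=3$.
\item The fractional chromatic number of the product is the least fractional chromatic number of a factor. This is due to Zhu \cite{Zhu}.
\end{itemize}
Both extend to infinite factors by passing to finite subgraphs. As $\Gamma(E)$ is a subgraph of each $\Gamma(E_v)$, the first assertion now follows from Theorem~\ref{thm: main}. For the same reason, $t=\chi_f(\Gamma(E))$ is at most $\chi_f(\Gamma(E_v))$ for every $v\in\Sigma$.

The number $t$ is finite. Indeed, for finite $v\in\Sigma$, each coset of $\cO_v$ in $E_v$ is properly coloured by the cosets of the maximal ideal, and no edge joins distinct cosets of $\cO_v$.

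Take $B$ from Proposition~\ref{prop: correspondence}(2), and let $k>t$. Let $W\subset E_{S_k}$ be finite. By Theorem~\ref{thm: recurrence}, the random set $\{w\in W: Q_w\one_B(x)\geq1/k\}$ is almost surely independent. Since $Q_w\one_B\leq1$ has integral at least $1/t$, this set contains each $w\in W$ with probability at least $1/t-1/k$. Thus $S_k$ is non-empty and
$$\min_{v\in S_k}\chi_f(\Gamma(E_v))=\chi_f(\Gamma(E_{S_k}))\leq(1/t-1/k)^{-1}.$$
Let $k\to\infty$.
\end{proof}

We can now compare planes over number fields with the Euclidean plane.

\begin{corol}\label{corol: real}
Let $F\subset\bR$ be a number field and let $k\geq2$. Suppose that $-1$ is a square in $F_v$ for every finite place $v$ which lies over $2$ or has $q_v<4(k-1)^2$. Then $F^2$ is $k$-colourable if and only if $\bR^2$ is. If the hypothesis holds with $k=6$, then $\chi(F^2)=\chi(\bR^2)$.
\end{corol}

\begin{proof}
The extension $F(i)/F$ is unramified at the odd primes. So $S_k$ is the non-empty set of real places of $F$, and $\Gamma(E_{S_k})$ is a power of $\Gamma(\bC)$. A power of a graph has the same chromatic number as the graph, as one sees from a projection and the diagonal map. The first claim follows from Theorem~\ref{thm: main}. The hypothesis for $k=6$ implies it for all smaller $k$. Since $\chi(F^2)\leq\chi(\bR^2)\leq7$, the second claim follows.
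\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: quadratic}]
Let $v$ be a place of $\bQ(\sqrt d)$ above a prime $p<100$. If $p\equiv1\pmod4$, then $-1$ is already a square in $\bQ_p$. If $p=2$ or $p\equiv3\pmod4$, the hypotheses make $-d$ a square in $\bQ_p$, so $-1=-d/d$ is a square in $F_v$. Corollary~\ref{corol: real} applies with $k=6$.
\end{proof}

\begin{eg}
The number $-2351$ is congruent to $1$ modulo $8$, and it is a non-zero square modulo $3$, $7$, $11$, $19$, $23$ and $31$. Corollary~\ref{corol: real} with $k=4$ gives $\chi(\bQ(\sqrt{2351})^2)\geq5$.
\end{eg}

\begin{eg}
The field $F=\bQ(\sqrt3,\sqrt5,\sqrt7,\sqrt{11})$ satisfies $\chi(F^2)=\chi(\bR^2)$. Indeed, $-7$ is a square in $\bQ_2$. Also, $3$ is a non-residue modulo $7,19,31,43,67,79$, the number $5$ is a non-residue modulo $3,23,47,83$, the number $7$ is a non-residue modulo $11$ and $71$, and $11$ is a non-residue modulo $59$.
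\end{eg}

\begin{eg}
The chromatic numbers of planes over imaginary quadratic fields other than $\bQ(i)$ are finite but unbounded. Finiteness was noted in the proof of Theorem~\ref{thm: hasse}. Given $k\geq 2$, let $d$ be a prime congruent to $1$ modulo $(4k^2)!$, and let $F=\bQ(\sqrt{-d})$. Then $d$ is a square in $\bQ_p$ for all $p\leq4k^2$, so the set $S_k$ for $F(i)/F$ is empty. Hence $\chi(F^2)>k$.
\end{eg}

\appendix
\section{Invariant measures and sublattices}

We include the proofs of two standard facts used above.

\begin{proof}[Proof of Proposition~\ref{prop: correspondence}]
The group $E\rtimes K$ acts on $\Gamma(E)$ by automorphisms. It is solvable, so each of its continuous affine actions on a non-empty compact convex set has a fixed point.

For (1), let $X\subset\{1,\ldots,k\}^E$ be the compact space of proper colourings, and let $\mu$ be an invariant probability measure on it. Let $B_j$ be the set of colourings which give $0$ the colour $j$.

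For (2), let $X\subset\{0,1\}^E$ be the compact space of independent sets, and put $t=\chi_f(\Gamma(E))$. Every finite $W\subset E$ has a random independent subset which contains each point of $W$ with probability at least $1/t$. A weak$^*$ limit of their laws is a measure on $X$ with this property at every point of $E$. Such measures form a compact convex invariant set, and we let $\mu$ be a fixed point. Let $B$ be the event that the independent set contains $0$.

In both cases the sets are $K$-invariant, since rotations fix $0$. Each is disjoint from its image under $T^1$, since $0$ is adjacent to $\pm1$.
\end{proof}

\begin{lemma}\label{lemma: lattice}
Let $\mathcal H\subset L^2(X,\mu)$ be a closed subspace which contains the constants and is closed under complex conjugation and under $f\mapsto|f|$. Then $\mathcal H=L^2(X,\mathcal F,\mu)$ for a sub-$\sigma$-algebra $\mathcal F$.
\end{lemma}

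\begin{proof}
The real functions in $\mathcal H$ are closed under maxima and minima, so $\mathcal F=\{C:\one_C\in\mathcal H\}$ is a $\sigma$-algebra, and $L^2(X,\mathcal F,\mu)\subset\mathcal H$. If $f\in\mathcal H$ is real and $s\in\bR$, then $\min(1,n\max(f-s,0))$ converges in $L^2$ to the indicator of $\{f>s\}$. So $f$ is $\mathcal F$-measurable.
\end{proof}

\end{document}
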